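# Dyson's $T^4$ law for the quantum Heisenberg ferromagnet

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove Dyson's 1956 low-temperature expansion for the nearest-neighbour quantum Heisenberg ferromagnet on $\mathbb Z^3$, for every spin. We determine the spontaneous magnetization through order $T^4$ and the free energy through order $T^5$. These are the first orders at which spin waves interact, and we obtain Dyson's exact coefficient. The expansions are uniform in the magnetic field, and the remainders have the predicted size up to logarithms.

## 1. Results

Fix $S\in\{\frac12,1,\frac32,\dots\}$. On $\Lambda=(\mathbb Z/L\mathbb Z)^3$ let
$$H=\sum_{\{x,y\}}(S^2-\mathbf S_x\cdot\mathbf S_y)+h\sum_x n_x,\qquad n_x=S-S_x^3,$$
where the first sum is over nearest-neighbour edges. The free energy $f(\beta,h)=-\lim_{L\to\infty}(\beta L^3)^{-1}\log\operatorname{Tr}e^{-\beta H}$ is concave in $h$. Let $\rho(\beta,h)$ be its right derivative in $h$. The spontaneous magnetization is $m(\beta)=S-\rho(\beta,0)$.

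Write $\int dk$ for the normalized integral over $[-\pi,\pi]^3$, and put
$$\mathcal D(k)=\sum_{i=1}^3(1-\cos k_i),\qquad \varepsilon=2S\mathcal D,\qquad \theta=\frac1{4\pi S\beta},\qquad z=e^{-\beta h}.$$
Dyson's constant is
$$Q=1+\frac43\,\frac{\Gamma}{2S-\Gamma}+\frac{\alpha}{3S},$$
where
$$\Gamma=\int\frac{(\cos k_1-\cos k_2)^2}{2\mathcal D(k)}dk\approx0.21,\qquad \alpha=\int\frac{\sum_i\cos k_i}{\mathcal D(k)}dk\approx0.52 .$$
Since $|\cos k_1-\cos k_2|\le\mathcal D$, we have $\Gamma\le\frac12<2S$.

**Theorem 1.** There are $\beta_0$ and $C$, depending only on $S$, such that for $\beta\ge\beta_0$, uniformly in $h\ge0$,
$$\rho(\beta,h)=\int\frac{dk}{e^{\beta(\varepsilon(k)+h)}-1}+\frac{3\pi Q}{2S}\,\mathrm{Li}_{3/2}(z)\,\mathrm{Li}_{5/2}(z)\,\theta^4+O(\beta^{-9/2}\log^C\beta),$$
$$\beta f(\beta,h)=\int\log\big(1-e^{-\beta(\varepsilon(k)+h)}\big)dk-\frac{3\pi Q}{4S}\,\mathrm{Li}_{5/2}(z)^2\,\theta^4+O(\beta^{-9/2}\log^C\beta).$$
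In particular,
$$\begin{aligned}m(\beta)=S&-\zeta(\tfrac32)\theta^{3/2}-\frac{3\pi}4\zeta(\tfrac52)\theta^{5/2}-\frac{33\pi^2}{32}\zeta(\tfrac72)\theta^{7/2}\\&-\frac{3\pi Q}{2S}\zeta(\tfrac32)\zeta(\tfrac52)\theta^4+O(\theta^{9/2}|\log\theta|^C).\end{aligned}$$

### Previous results

Dyson [D] derived these expansions by a non-rigorous argument. Conlon–Solovej [CS] and Tóth [T] proved upper bounds on $f$ of the correct order for $S=\frac12$. Correggi and Giuliani [CG] obtained the free-magnon free energy as $S\to\infty$ with $\beta S$ fixed. They singled out two problems as beyond existing methods: proving spontaneous magnetization, and confirming Dyson's computation.

At fixed $S$, Correggi, Giuliani and Seiringer [CGS] proved the leading $T^{5/2}$ term of $f$; see [NS, Kl] for lower dimensions. Benedikter [B] proved an upper bound containing an interaction correction as $S\to\infty$. In 2026, preprints of OpenAI established spontaneous magnetization [O1], Bloch's $T^{3/2}$ law [O2], and the $T^{5/2}$ term of $m$ with error $o(T^{5/2})$ [O3].

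All the fixed-spin asymptotics just listed are those of non-interacting magnons. Theorem 1 settles the second problem of [CG]. To my knowledge, the $T^{7/2}$ and $T^4$ terms of $m$ and the expansion of $f$ through $T^5$ are new.

### Method

The first step is an infrared bound for nonnegative test functions. Let $|x|$ be the sup-norm distance from the origin. For a site or a number write $\langle x\rangle=1+|x|$. Put
$$b_x=S_x^+/\sqrt{2S},\qquad b(\varphi)=\sum_x\varphi(x)b_x,\qquad \mathcal N(\varphi)=\sum_{x,y}\frac{\varphi(x)\varphi(y)}{\langle x-y\rangle}.$$

**Theorem 2.** For $\beta\ge\beta_0$, $L\ge\beta$, $h\ge L^{-2}$ and $\varphi\ge0$, the Gibbs state satisfies
$$\int_0^\beta\langle e^{tH}b(\varphi)e^{-tH}b^\dagger(\varphi)\rangle dt\le C\mathcal N(\varphi),\qquad \langle b^\dagger(\varphi)b(\varphi)\rangle\le\frac C\beta\mathcal N(\varphi),\qquad\langle b_0^\dagger b_0\rangle\le C\beta^{-3/2}.$$

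Its proof adapts three ideas of [O1]: stable polynomials bound multi-point probabilities, a determinant identity produces a Markov walk among exposed loops, and sparse sets control the obstacles. We use them in a field and without pins, together with a Gaussian inequality in the spirit of Newman [N]. No result of [O1–O3] is assumed.

We then combine the infrared bound with the equations of motion, as [BFLLS] did for classical rotators. The interaction is not small, so the two-magnon problem must be solved exactly. Several error terms are of order $T^4$ by crude power counting, and we improve them using gradients and inversion symmetry.

## 2. A Gaussian inequality

We call $b_x$ an annihilator and $b_x^\dagger$ a creator. They satisfy $[b_x,b_y^\dagger]=\delta_{xy}(1-n_x/S)$ and $[b_x,n_y]=\delta_{xy}b_x$. For $X=(x_1,\dots,x_k)$ put $b_X=\prod_i b_{x_i}$, and $b(\Psi)=\sum_X\Psi(X)b_X$.

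Orient each edge $e=(x,y)$ in the positive direction, and put
$$d_e=\delta_x-\delta_y,\qquad\nabla_e\varphi=\varphi(x)-\varphi(y),\qquad b_e=b_xb_y,\qquad J_e=n_yb_x-n_xb_y .$$
With $\Delta$ the lattice Laplacian, the spin commutation relations give
$$[H,b(\varphi)]=b\big((S\Delta-h)\varphi\big)+W(\varphi),\qquad W(\varphi)=\sum_e\nabla_e\varphi\,J_e. \tag{2.1}$$

For $0\le t_1\le\dots\le t_k\le\beta$ define
$$\langle A_k(t_k)\cdots A_1(t_1)\rangle=Z^{-1}\operatorname{Tr}\big[e^{-(\beta-t_k)H}A_k\cdots e^{-(t_2-t_1)H}A_1e^{-t_1H}\big].$$
Products are always time-ordered, and the written order is kept at equal times. An operator without a time argument is at time $0$. Put
$$G_t(x)=\langle b_x(t)b_0^\dagger\rangle,\qquad\gamma=G_\beta,\qquad\text{so that}\quad G_0=\gamma+(1-\langle n_0\rangle/S)\delta_0. \tag{2.2}$$
Each $G_t$ is nonnegative, even and positive definite.

A creator at $y$ and an annihilator at $x$ have expectation $G_\tau(x-y)$, where $\tau$ is the time from the creator to the annihilator, measured forward around the circle of length $\beta$. We call this a *line* of duration $\tau$. At equal times, $\tau=\beta$ if the creator is on the left.

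**Slots.** Replace each site by $2S$ spin-$\frac12$ *slots* $i$, with raising operators $\sigma_i$ and transpositions $P_{ij}$. Let
$$H^\kappa=\sum_{\{i,j\}}\kappa_{ij}(1-P_{ij})+h\sum_i\sigma_i^\dagger\sigma_i ,$$
where $\kappa_{ij}$ is $\frac12$ for slots at neighbouring sites, $\kappa$ for slots at the same site, and $0$ otherwise. Define $b_x$ and $n_x$ from the total spin at $x$. The $\kappa$-term commutes with these total spins, and its kernel is the spin-$S$ space. So (2.1) still holds, and the correlations of site operators converge to those of $H$ as $\kappa\to\infty$. Until the end of Section 3 we work with $H^\kappa$, with constants independent of $\kappa$.

**Lemma 1.** Let $\mathcal O$ be a time-ordered product of $k$ annihilators $A_i$ and $k$ creators $B_j$, each belonging to a site or a slot. Let $G_{ij}$ be the expectation with all factors except $A_i,B_j$ deleted. For all $u_i,v_j>0$,
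$$0\le\langle\mathcal O\rangle\prod_iu_i\prod_jv_j\le\frac1{k!}\Big(\sum_{i,j}u_iv_jG_{ij}\Big)^k. \tag{2.3}$$
Consequently, with the maximum over all matchings $\pi$,
$$\langle\mathcal O\rangle\le C_k\max_\pi\prod_iG_{i\pi(i)}. \tag{2.4}$$

*Proof.* A polynomial is *stable* if it has no zero with all variables in the open upper half-plane. The property "stable or zero" is preserved by limits, by setting a variable to $0$, and by derivatives in nonnegative directions. A convex combination of a stable multi-affine polynomial and its image under a transposition of variables is stable [BBL, Theorem 4.20].

Identify a set of down slots with the monomial $\prod\zeta_i$. The operator $e^{u\sigma_i}$ substitutes $\zeta_i+u$ for $\zeta_i$. The operator $e^{-v\sigma_i^\dagger}$ substitutes $\zeta_i/(1-v\zeta_i)$ and multiplies by $1-v\zeta_i$. Both preserve stability when $\operatorname{Im}u,\operatorname{Im}v>0$. So does $e^{-tH^\kappa}$, by Trotter's formula.

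In the operator whose trace is $Z\langle\mathcal O\rangle$, replace $A_i$ by $e^{u_iA_i}$ and $B_j$ by $e^{-v_jB_j}$. Call the result $\mathcal R(u,v)$. Then $\mathcal R(u,v)\prod_i(\zeta_i+\zeta_i')$ is stable in $(\zeta,\zeta',u,v)$. Applying $\prod_i(\partial_{\zeta_i}+\partial_{\zeta'_i})$ and setting $\zeta=\zeta'=0$ gives $\operatorname{Tr}\mathcal R(u,v)$. This polynomial equals $Z$ at the origin, so it is stable.

Now fix $u,v>0$. Conservation of the number of down spins gives $Z^{-1}\operatorname{Tr}\mathcal R(su,sv)=\phi(-s^2)$, for a polynomial $\phi(y)=\sum_l\phi_ly^l$ with $\phi_0=1$ and $\phi_1=\sum u_iv_jG_{ij}$. By stability, all zeros of $\phi$ are negative. Hence $\phi_k\le\phi_1^k/k!$. All matrices involved have nonnegative entries, so $\phi_k\ge\langle\mathcal O\rangle\prod u_i\prod v_j\ge0$. This proves (2.3).

By duality for the assignment problem, one can choose $u,v$ with $u_iv_jG_{ij}\le1$ and equality along a maximal matching. If some $G_{ij}$ vanish, first increase all of them slightly. This gives (2.4). ∎

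## 3. Proof of Theorem 2

Let $\epsilon(h)=\sup_{\varphi\ge0}(\varphi,\gamma*\varphi)/\mathcal N(\varphi)$. It is continuous in $h$ and tends to $0$ as $h\to\infty$. Also $\gamma\le\gamma(0)\le\epsilon$.

We prove the three bounds assuming $\epsilon\le\epsilon_0$, a small constant depending only on $S$. The second bound then gives $\epsilon\le C/\beta\le\epsilon_0/2$. By continuity, the assumption holds for all $h\ge L^{-2}$.

**Step 1: sparse sets.** Call a nonempty $T\subset\Lambda$ *sparse* if $\mathcal N(1_T)\le2|T|$, and put $n_T=\prod_{x\in T}n_x$. Then
$$\langle n_T\rangle\le(C\epsilon)^{|T|},\qquad\langle(n_Tb_x)(t)\,b_y^\dagger(s)\rangle\le(C\epsilon)^{|T|}\sum_{a\in T\cup\{x\}}G_{t-s}(a-y), \tag{3.1}$$
with $t-s$ taken modulo $\beta$. To see this, expand $n_T$ in slots and note that slot two-point functions are at most $2S\,G$. Apply (2.3) with all $u_i=1$, with $v_j=1/\epsilon$ on $T$, and with the weight of $b_y^\dagger$ equal to the reciprocal of the sum in (3.1). Then $\sum u_iv_jG_{ij}\le C|T|$. The symmetric bound holds with $b_y^\dagger n_T$ at time $s$.

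**Step 2: a random walk among holes.** Place independent Poisson marks of rate $\kappa_{ij}$ on the pairs of slots during $[0,\beta)$. Follow slots forward in time, crossing at marks and identifying $\beta$ with $0$. This produces loops $\xi$ with winding numbers $|\xi|$. As in [T],
$$Z=\mathbf E\prod_\xi(1+z^{|\xi|}),\qquad Z\langle\sigma_j(t)\sigma_i^\dagger(s)\rangle=\mathbf E\Big[1_{(j,t)\in\xi_0}\,e^{-h\ell}\prod_{\xi\ne\xi_0}(1+z^{|\xi|})\Big].$$
Here $\xi_0$ is the loop through $(i,s)$, and $\ell$ is the travel time along it to $(j,t)$.

Write $1+z^{|\xi|}=2z^{|\xi|}+(1-z^{|\xi|})$ and expand. Call *holes* the slots on loops that receive the first term. A choice of holes is a set $\eta_0$ of slots whose transport $\eta_t$ by the marks satisfies $\eta_\beta=\eta_0$. Let $\omega$ consist of $\eta_0$ and the marks touching the holes. The weight of the hole loops depends only on $\omega$. Given $\omega$, the other marks are still Poisson, on the pairs of non-holes.

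Let $\pi_{s,t}$ be the matrix transporting the non-holes from time $s$ to time $t$. For $s<t<s+\beta$ put $A=e^{-h(t-s)}\pi_{s,t}$ and $B=e^{-h(s+\beta-t)}\pi_{t,s+\beta}$. In the two formulas above, the non-hole loops contribute respectively $\det(1-BA)$ and
$$\det(1-BA)\,[A(1-BA)^{-1}]_{ji}=-\partial_\mu\det\big(1-(B+\mu|i\rangle\langle j|)A\big)\big|_{\mu=0}.$$

Discretize time, and represent each possible mark on a pair $\{i',j'\}$ by a factor $1-\vartheta\,dd^{\mathsf T}$, where $d=\delta_{i'}-\delta_{j'}$ and the $\vartheta$ are independent Bernoulli variables. Since $dd^{\mathsf T}$ has rank one, the last determinant is an affine function of each $\vartheta\in\mathbb R$. Its conditional mean is therefore obtained by replacing $\pi$ with its conditional mean $\bar\pi$. This identity passes to the continuum limit.

The matrix $\bar\pi$ describes a Markov walk that jumps between non-holes at rates $\kappa_{ij}$ and is carried along by the marks of $\omega$. Let this walk run with $\omega$ repeated periodically, and define
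$$G_\omega(j,t;i,s)=\sum_{l:\,t+l\beta>s}e^{-h(t+l\beta-s)}\,\bar\pi_{s,t+l\beta}(j,i).$$
Set $G_\omega=0$ if an endpoint is a hole. For sites, sum over the slots at both ends and divide by $2S$.

Weight $\omega$ by its hole loops and by $Z^{-1}\det(1-z\bar\pi_{0,\beta})$. We obtain a probability law $\mathbb P$ with $\mathbb E\,G_\omega(x,t;y,s)=G_{t-s}(x-y)$.

Call a site *blocked* if one of its slots is a hole. Then
$$\begin{gathered}\mathbb P(T\text{ blocked at }t)\le2^{|T|}\langle n_T\rangle,\\ \mathbb E\big[1_{T\text{ blocked at }t}\,G_\omega(x,t;y,s)\big]\le2^{|T|}\langle(n_Tb_x)(t)b_y^\dagger(s)\rangle,\end{gathered} \tag{3.2}$$
and symmetrically at time $s$. Indeed, choose one hole over each site of $T$. The at most $|T|$ loops through these slots have weight $2z^{|\xi|}$ on the left, and weight $z^{|\xi|}$ on the right. Summing over the status of any other loop restores $1+z^{|\xi|}$.

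**Step 3: geometry at a fixed time.** A *cluster* is a component of the blocked sites for sup-norm adjacency. If some cluster has diameter at least $L/20$, call every site *bad* and put $r_x=\lfloor L/20\rfloor$.

Otherwise, fill each cluster $\mathcal K$ by adding the nearest-neighbour components of its complement that it encloses. Let $\partial\mathcal K$ be the set of sites at distance $1$ from the filled cluster. This set is nearest-neighbour connected [Ke, Lemma 2.23]. The $1$-neighbourhood of a cluster is nearest-neighbour connected and misses all other clusters. It follows that filled clusters are nested or at distance at least $2$.

In this case call $x$ *bad* if it lies in a maximal filled cluster, and let $r_x$ be the diameter of that cluster. The other sites are *good* and have $r_x=0$. For maximal $\mathcal K$, all sites of $\partial\mathcal K$ are good.

There are deterministic families $\mathcal S_n$, each of at most $C^{2^n}$ sparse sets of size $2^n$, such that
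$$x\text{ bad}\ \Longrightarrow\ x+T\text{ is blocked for some }n\ge0\text{ and }T\in\mathcal S_n\text{ with }r_x<3\cdot10^{n+1}. \tag{3.3}$$
We use the tree construction of [R]. Say that $y$ is *$n$-crossed* if a blocked sup-norm path joins the ball $B(y,10^n)$ to distance $3\cdot10^n$ from $y$.

For $n\ge1$, take points of the path at distances $15\cdot10^{n-1}$ and $25\cdot10^{n-1}$ from $y$, and round them to $y+10^{n-1}\mathbb Z^3$. The two resulting points are $(n-1)$-crossed, and there are boundedly many possibilities for them. Their balls of radius $3\cdot10^{n-1}$ lie in $B(y,3\cdot10^n)$ and are at least $3\cdot10^{n-1}$ apart.

Iterate, and choose a blocked site in each final ball. The resulting set is sparse because $1+\sum_{l\ge0}2^l/(3\cdot10^l)<2$. If $x$ is bad and $3\cdot10^n\le r_x<3\cdot10^{n+1}$, some site within distance $C10^n$ of $x$ is $n$-crossed. If $r_x<3$, use a single nearby blocked site. This proves (3.3). By (3.1) and (3.2), $\mathbb E\langle r_x\rangle^6\le C$.

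**Step 4: discarding bad endpoints.** Put
$$D(\varphi)=\int_0^\beta(\varphi,G_t*\varphi)\,dt=\frac1\beta\,\mathbb E\int_0^\beta\!\!\int_0^\beta\sum_{x,y}\varphi(x)G_\omega(x,t;y,s)\varphi(y)\,ds\,dt .$$
Since $G_t$ is positive definite, $\sum_{x,y}\varphi(x)G_t(x+a-y)\varphi(y)\le(\varphi,G_t*\varphi)$ for every $a$. By (3.1)–(3.3), the terms with $x$ bad at time $t$ therefore contribute at most
$$\sum_{n\ge0}(C\epsilon)^{2^n}(2^n+1)D(\varphi)\le\tfrac14D(\varphi).$$
The same holds for $y$ bad at time $s$. Thus $D(\varphi)$ is at most twice the contribution of two good endpoints.

**Step 5: an energy estimate.** For a slot $i$ at $x$, let $F(i,s)=\varphi(x)1_{x\text{ good at }s}$. Put $u(j,t)=\int_0^\beta\sum_iG_\omega(j,t;i,s)F(i,s)\,ds$.

The function $u\ge0$ is periodic in time. Between marks of $\omega$ it solves the heat equation on the non-holes with killing rate $h$ and source $F$. At marks its values are permuted. Hence
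$$I:=\int_0^\beta\sum_iFu\,dt=\int_0^\beta\Big[\sum_{\{i,j\}}\kappa_{ij}(u_i-u_j)^2+h\sum_iu_i^2\Big]dt\ge c\int_0^\beta\mathcal Q_t\,dt .$$
Here $\bar u(x)$ is the sum of $u$ over the slots at $x$, and $\mathcal Q_t=\sum|\nabla_e\bar u|^2+L^{-2}\sum\bar u^2$, with both sums restricted to good sites.

Suppose good sites exist at time $t$. Extend $\bar u$ from the good sites to a function $\tilde u$ on $\Lambda$, giving it the value $\min_{\partial\mathcal K}\bar u$ on each maximal filled cluster. A filled cluster of diameter $r$ meets $O(\langle r\rangle^3)$ edges. On each of them, connectedness of $\partial\mathcal K$ gives
$$|\nabla_e\tilde u|^2\le C\langle r\rangle^3\sum_{e'\subset\partial\mathcal K}|\nabla_{e'}\bar u|^2 .$$
Each site belongs to boundedly many sets $\partial\mathcal K$. With $\psi=(-\Delta+L^{-2})^{-1}\varphi$, Cauchy–Schwarz gives
$$\sum_iFu\le\sum_x\varphi\tilde u=\sum_e\nabla_e\psi\,\nabla_e\tilde u+L^{-2}\sum_x\psi\tilde u\le C(\mathcal A_t\mathcal Q_t)^{1/2},$$
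where
$$\mathcal A_t=\sum_x\langle r_x\rangle^6\Big(\sum_{e\ni x}|\nabla_e\psi|^2+L^{-2}\psi(x)^2\Big).$$
So $I\le C\int_0^\beta\mathcal A_t\,dt$. Since $\mathbb E\mathcal A_t\le C(\varphi,\psi)\le C\mathcal N(\varphi)$, Step 4 yields $D(\varphi)\le C\mathcal N(\varphi)$.

**Step 6: equal times.** By (2.4), $\langle(n_yb_x)(t)b_0^\dagger\rangle\le C\gamma(0)(G_t(x)+G_t(y))$. Then (2.1) gives $\partial_tG_t\le S'\Delta G_t+C\gamma(0)G_t$, for some $S'\in[S,S+1]$. With $\tilde p_t=e^{tS'\Delta}$, the maximum principle gives
$$G_t\le e^{C\gamma(0)(t-s)}\,\tilde p_{t-s}*G_s\qquad(s\le t). \tag{3.4}$$

Let $\tau=\min(\beta/2,1/\gamma(0))$. Take $t=\beta$, integrate over $\beta-s\in[\tau,2\tau]$, and use positive definiteness of $G_s$:
$$\tau\,(\varphi,\gamma*\varphi)\le CD(\tilde p_{\tau/2}\varphi).$$
For $\varphi=\delta_0$ we have $\mathcal N(\tilde p_{\tau/2})\le C\tau^{-1/2}$, so $\gamma(0)\le C\max(\beta^{-3/2},\gamma(0)^{3/2})$. Since $\gamma(0)\le\epsilon_0$, this forces $\gamma(0)\le C\beta^{-3/2}$, and thus $\tau=\beta/2$. Finally, $D(\tilde p_{\tau/2}\varphi)\le D(\varphi)$ gives the second bound. ∎

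## 4. Tools for the expansion

Return to spin $S$, and fix $\beta\ge\beta_0$ and $h>0$. Time-ordered correlations of local operators and their time derivatives are bounded uniformly in $L$, by Hölder's inequality. We pass to a subsequence $L\to\infty$ along which all these correlations converge, and work on $\mathbb Z^3$. The equations of motion, (2.4), (3.4) and Theorem 2 persist. Write $\rho=\langle n_0\rangle$. This equals $\rho(\beta,h)$ wherever $f$ is differentiable in $h$.

**Conventions.** Put $\lambda=\beta^{-3/2}$. From now on, $A\lesssim B$ and $A=O(B)$ mean $|A|\le C(\log\beta)^CB$, uniformly in $h$. The target accuracy is $O(\lambda^3)$. When an edge is the argument of a function on sites, it stands for its first endpoint.

### 4.1 Bounds on lines

Let $p_t=e^{t(S\Delta-h)}$, and put
$$w_t(x)=\langle t\rangle^{-3/2}e^{-c|x|/\sqrt{\langle t\rangle}},\qquad w_t'(x)=\frac{\langle x\rangle}{\langle t\rangle}w_t(x).$$
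The constant $c>0$ may decrease finitely many times. We use the standard heat kernel bounds
$$p_t\lesssim w_t,\qquad\nabla p_t\lesssim w_t'\lesssim\langle t\rangle^{-1/2}w_t,\qquad\nabla\nabla p_t\lesssim\langle t\rangle^{-1}w_t,\qquad w_s*w_t\lesssim w_{s+t}.$$
The factor $\langle x\rangle$ in $w'_t$ comes from the evenness of $p_t$. Define
$$q_t(x)=\big(\sqrt{\langle t\rangle}+|x|\big)^{-3}\big(1+|x|/\sqrt\beta\big)^{-1},\qquad\Phi=q_\beta+q_\beta*\gamma,\qquad\bar G_t=q_t+\Phi .$$
The function $\bar G_t$ decreases in $t$, and $\bar G_t\lesssim\Phi\lesssim\lambda$ for $t\ge\beta/8$.

**Lemma 2.** For $s,t\in[0,\beta]$,
$$G_t\lesssim\bar G_t,\qquad\bar G_t(x+y)\lesssim\big(1+|y|/\sqrt{\langle t\rangle}\big)^4\,\bar G_t(x),\qquad w_s*\bar G_t\lesssim\bar G_{s+t}. \tag{4.1}$$
For all $s,t\ge0$ with $s+t\ge\beta/8$,
$$\|w_s*\bar G_t\|_\infty\lesssim\lambda(1+s/\beta)^{-1/2}. \tag{4.2}$$

*Proof.* By (3.4) and (2.2), $G_t\lesssim w_t+w_t*\gamma$. Inserting the case $t=\beta$ into the last term gives $G_t\lesssim w_t+\Phi$. The second bound follows from the formula for $q_t$. It implies the third, except for the part $q_t$ when $s>t$. In that case use $q_t\lesssim q_s+q_t1_{|x|^2\le\langle s\rangle}$ and $\|q_t\|_1\lesssim1$.

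For (4.2), first note that $w_s*q_t\lesssim\langle s+t\rangle^{-3/2}$. Next, $w_s\lesssim w_s*w_s$, so positive definiteness and Theorem 2 give
$$\|w_s*\gamma\|_\infty\lesssim(w_s,\gamma*w_s)\lesssim\beta^{-1}\langle s\rangle^{-1/2}.$$
Combine this with $\gamma\lesssim\lambda$. ∎

For a function $F$ on sites or edges, and $0\le u\le\beta$, define the translation-invariant norm
$$[F]_u=\sup_{l\in\mathbb N_0}\ \langle l\rangle^{1/2}\,\big\|w_{u+l\beta}*|F|\big\|_\infty .$$
Changing $c$ gives an equivalent norm. With $\bar w_t=\sum_{j\ge0}w_{t+j\beta}$, we have
$$[\bar G_t]_u+[\bar w_t]_u\lesssim\lambda\qquad\text{if }t+u\ge\beta/2. \tag{4.3}$$

### 4.2 Moving operators in time

On one site, $n=\sum_{k=1}^{2S}c_k\,b^{\dagger k}b^k$. Here $c_1=1$, and $c_2=1/(2S-1)$ if $S\ge1$. Set $c_2=0$ if $S=\frac12$. Hence
$$J_e=-b^\dagger(d_e)b_e+c_2\big(b_y^{\dagger2}b_y^2b_x-b_x^{\dagger2}b_x^2b_y\big)+\cdots, \tag{4.4}$$
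where the dots are normal-ordered monomials on $e$ with at least three creators.

On functions of two sites, Dyson's interaction is
$$V=-\tfrac12\sum_e|1_e\rangle\langle d_e\otimes d_e|,\qquad1_e=\delta_{(x,y)}+\delta_{(y,x)} .$$
On functions of $k$ sites let $\mathcal L=S\sum_i\Delta_i+\sum_{i<j}V_{ij}$. Since $[b(\varphi),W(\psi)]=-\sum_e\nabla_e\varphi\,\nabla_e\psi\,b_e$, equation (2.1) gives
$$[H,b(\Psi)]=b\big((\mathcal L-kh)\Psi\big)+W(\Psi),\qquad W(\Psi)=\sum_X\Psi(X)\sum_iW(\delta_{x_i})\prod_{j\ne i}b_{x_j}.$$
Thus, inside any correlation with no other operator in the way,
$$b(\Psi)(t)=b(\Psi_\sigma)(t-\sigma)+\int_0^\sigma W(\Psi_s)(t-s)\,ds,\qquad\Psi_s=e^{s(\mathcal L-kh)}\Psi. \tag{4.5}$$
The adjoint identity moves creators forward in time.

Under $\mathcal L$, a particle jumps to a neighbouring site holding $n$ particles at rate $S-n/2$, and neighbouring particles swap at rate $\frac12$. For $k=2$ this is a Markov generator on all pairs. For any $k$ it is a Markov generator on *admissible* configurations, those with at most $2S$ particles per site. There it is reversible for
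$$M(X)=\prod_x\ \prod_{0\le n<n_x(X)}\Big(1-\frac n{2S}\Big).$$
Since $b_X=0$ for inadmissible $X$, we may restrict $\Psi_s$ in (4.5) to admissible configurations.

For $k=2$, put $U_s=e^{s(\mathcal L^*-2h)}$ and $U^0_s=p_s\otimes p_s$, acting on all pairs. A *close pair at $x$* is either $(x,x)$ or an edge containing $x$. For a close pair $X$, define at $h=0$
$$r_s(X,e)=-\big(U_s(d_e\otimes d_e)\big)(X),\qquad r^0_s(X,e)=-\big(U_s^0(d_e\otimes d_e)\big)(X).$$

**Lemma 3.** (a) If $X$ is a close pair at $x$, then
$$U_s(X,(a,a'))\lesssim w_s(a-x)\,w_s(a'-x),\qquad\nabla_aU_s(X,(a,a'))\lesssim w_s'(a-x)\,w_s(a'-x),$$
and likewise for the gradient in $a'$. Moreover,
$$r_s(X,e)\lesssim\langle x-e\rangle\langle s\rangle^{-3}w_s(x-e). \tag{4.6}$$

(b) If $k\le3$ and $M(X)=M(X')>0$, then on admissible configurations
$$\|e^{s\mathcal L}(\delta_X-\delta_{X'})\|_1\lesssim|X-X'|\,\langle s\rangle^{-1/2}.$$

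*Proof.* We may take $h=0$. Since $V(\varphi\otimes\varphi)\le0$, Duhamel's formula gives Liggett's inequality $e^{s\mathcal L}(\varphi\otimes\varphi)\le p_s\varphi\otimes p_s\varphi$. Taking $\varphi$ to be the indicator of the sites of $X$ proves the first bound.

Let $\mathsf A_a$ be the class of kernels bounded by a multiple of $\langle s\rangle^{-a}w_s(x)$. Let $\mathsf B_a\subset\mathsf A_{a-1/2}$ be those bounded by a multiple of $\langle x\rangle\langle s\rangle^{-a}w_s(x)$. Then $r^0\in\mathsf B_3$, and the first bound gives $r\in\mathsf A_{3/2}$. Write $\star$ for convolution over time and edges. Splitting the time integral in half shows that
$$\mathsf A_{3/2}\star\mathsf A_{3/2}\subset\mathsf A_{3/2},\qquad\mathsf A_{5/2}\star\mathsf B_2\subset\mathsf B_2,\qquad\mathsf B_3\star\mathsf B_3\subset\mathsf B_3,$$
in either order.

Duhamel's formula reads $r=r^0+r^0\star r=r^0+r\star r^0$. Multiplication by time is a derivation for $\star$. So, on edges,
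$$(sr)=(\delta+r)\star(sr^0)\star(\delta+r).$$
One use of this identity gives $r\in\mathsf A_{5/2}$, and a second gives $r\in\mathsf B_3$. The case $X=(x,x)$ follows from $r=r^0+r^0\star r$. This proves (4.6).

Next,
$$U_s(X,\cdot)=U^0_s(X,\cdot)+\tfrac12\int_0^s\sum_er_v(X,e)\,U^0_{s-v}1_e\,dv .$$
Take the gradient in $a$. For $v\le s/2$, use $\langle a-e\rangle\le\langle a-x\rangle+|e-x|$ and $r\in\mathsf A_{5/2}$. The range $v\ge s/2$ contributes at most a multiple of
$$\langle s\rangle^{-1}w_s(a-x)w_s(a'-x)\int_0^s\langle s-v\rangle^{-2}dv .$$
This proves (a).

For (b), any two of the particles follow the two-particle process. By (a), they are adjacent at time $v$ with probability $\lesssim\langle v\rangle^{-3/2}$. Each $V_{ij}$ contains two gradients. So Duhamel's formula bounds the total variation distance from independent walks by
$$C\int_0^s\langle v\rangle^{-3/2}\langle s-v\rangle^{-1}dv\lesssim\langle s\rangle^{-1}.$$
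The laws started from $X$ and $X'$ are therefore at distance $\lesssim|X-X'|\langle s\rangle^{-1/2}$. Reversibility gives (b). ∎

## 5. Reduction to two magnons

From now on $t\in[0,\beta]$ and $u=\beta-t$. Put
$$l_*=\lceil\beta^6\rceil,\qquad g_u=\sum_{l=0}^{l_*}p_{u+l\beta},\qquad\nu=\sum_{l\ge1}p_{l\beta},\qquad\mathcal J_t(e)=\langle J_e(t)b_0^\dagger\rangle .$$
The number $\nu(0)$ is the Bose integral for $\rho$ in Theorem 1.

Apply (4.5) over $l_*+1$ periods, using (2.2) between periods. By (4.2), the truncation errors are $O(\lambda l_*^{-1/2})$. Hence
$$\gamma(a)=(1-\rho/S)\,\nu(a)+\int_0^\beta\sum_e(g_ud_e)(a)\,\mathcal J_t(e)\,dt+O(\lambda^3). \tag{5.1}$$
For any function $F$ on edges,
$$\sum_e|(g_ud_e)(a)F(e)|\lesssim\sum_{l\le l_*}\langle u+l\beta\rangle^{-1/2}\langle l\rangle^{-1/2}[F]_u\lesssim\langle u\rangle^{-1/2}[F]_u. \tag{5.2}$$
Call a contribution to $\mathcal J_t$ *negligible* if its norm $[\,\cdot\,]_u$ is $\lesssim\lambda^3(\langle t\rangle^{-1/2}+\langle u\rangle^{-1/2})$. Such a term contributes $O(\lambda^3)$ to (5.1).

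### 5.1 The current gains a gradient

**Lemma 4.** We have $\mathcal J_t(e)\lesssim\lambda\langle u\rangle^{-1/2}\bar G_t(e)$, and
$$\begin{aligned}\langle(J_eb_a)(t)\,b_0^\dagger b_y^\dagger\rangle\lesssim\langle u\rangle^{-1/2}\big[&\Phi(e-a)\bar G_t(e)\bar G_t(e-y)\\&+\lambda\bar G_t(e)\bar G_t(a-y)+\lambda\bar G_t(a)\bar G_t(e-y)\big].\end{aligned}$$

*Proof.* Call the creators at time $0$ *sources*. In the first term of (4.4), move $b^\dagger(d_e)$ forward by $u/2$. We obtain three kinds of terms:

- one creator at $(x',t+u/2)$, with coefficient $\lesssim\langle u\rangle^{-1/2}w_u(x'-e)$;
- the operators $J_{e'}^\dagger(t+s)$ for $s\le u/2$, with coefficients $\lesssim\langle s\rangle^{-1}w_s(e'-e)\,ds$;
- the higher terms of (4.4).

Apply (2.4). A line from a non-source creator has duration at least $\beta/2$. Bound it by $\Phi$ if it ends at $b_a$, and by $\lambda$ otherwise. A line from a source ends at $(a,t)$, $(e,t)$ or $(e',t+s)$. By the second bound in (4.1), we may replace $x'$ and $e'$ by $e$ in every line; the weights $w$ absorb the cost.

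The first kind of term now has the stated bound. The other two have total coefficient $\lesssim1$ and at least one more creator. That creator supplies a factor $\lambda\lesssim\langle u\rangle^{-1/2}$. ∎

By (2.4), $\rho=\gamma(0)+O(\lambda^2)$. So Lemma 4, (4.3), (5.1) and (5.2) give
$$\|\gamma-\nu\|_\infty+|\rho-\nu(0)|\lesssim\lambda^2. \tag{5.3}$$

### 5.2 Removing the three-magnon terms

For pairs $X,Y$ let $F_t(X,Y)=\langle b_X(t)\,b_Y^\dagger\rangle$.

**Lemma 5.** Up to a negligible term, $\mathcal J_t(e)=-\sum_y(p_ud_e)(y)\,F_t(e,(0,y))$.

*Proof.* All the operators below are translation covariant in $e$. For an operator $\mathcal O$ with translates $\mathcal O_x$, put $|\!|\!|\mathcal O|\!|\!|=[x\mapsto\langle\mathcal O_xb_0^\dagger\rangle]_u$.

Call a monomial *ordered of degree $k$* if:

- it has $k$ creators, all to the left of its $k+1$ annihilators;
- its times lie in $[t/2,\beta]$ and span at most $3\beta/4$.

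In each matching, its $k$ internal lines have duration at least $\beta/4$. The source line is bounded by a translate of $\bar G_{t/2}$. By (2.4) and (4.3),
$$|\!|\!|\mathcal O|\!|\!|\lesssim\lambda^{k+1}. \tag{5.4}$$
In particular, ordered terms of degree at least $3$ with total coefficient $\lesssim\beta$ are negligible.

*A parity estimate.* Let $\iota$ be inversion through the midpoint of $e$. Let $Y$ be a pair and $X$ a triple, both within distance $d$ of $e$. For $t\le t'\le\min(\beta,t+\beta/2)$,
$$|\!|\!|b_Y^\dagger(t')b_X(t)-b^\dagger_{\iota Y}(t')b_{\iota X}(t)|\!|\!|\lesssim\lambda^3\langle d\rangle\big(\langle t\rangle^{-1/2}+\langle\beta-t'\rangle^{-1/2}\big). \tag{5.5}$$
To prove this, write the difference as $b_Y^\dagger(b_X-b_{\iota X})+(b_Y^\dagger-b_{\iota Y}^\dagger)b_{\iota X}$. In the first term, move the annihilators back by $t/4$. In the second, move the creators forward by $(\beta-t')/4$. Inversion preserves $M$, so Lemma 3(b) and (5.4) bound the moved terms. The integrals in (4.5) are ordered of degree at least $3$, with total coefficient $\lesssim\beta$. This proves (5.5).

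By (5.4) and (5.5), all terms of (4.4) except the first are negligible. In the first term, move $b^\dagger(d_e)$ to time $\beta$. By cyclicity of the trace, this gives the stated main term. The error is
$$-\int_0^u\sum_{e'}\nabla_{e'}(p_sd_e)\,J_{e'}^\dagger(t+s)\,b_e(t)\,ds .$$
Here $J_{e'}^\dagger$ equals $-b_{e'}^\dagger b(d_{e'})$ plus monomials with at least three creators.

*The range $s\le\beta/2$.* Move $b(d_{e'})$ back to time $t$. Up to ordered terms of degree at least $3$ with total coefficient $\lesssim1$, we get
$$\int\sum_{e',a}\mathsf c_s(e',a)\,b_{e'}^\dagger(t+s)\,(b_ab_e)(t)\,ds,\qquad\mathsf c_s(e',a)=\nabla_{e'}(p_sd_e)\,(p_sd_{e'})(a).$$
The coefficient does not depend on the orientation of $e'$. It is odd under $\iota$, because $d_e$ is. Also
$$\sum_{e',a}|\mathsf c_s(e',a)|\big(\langle e'-e\rangle+\langle a-e\rangle\big)\lesssim\langle s\rangle^{-1}.$$
By (5.5), the norm is $\lesssim\lambda^3\int_0^u\langle s\rangle^{-1}(\langle t\rangle^{-1/2}+\langle u-s\rangle^{-1/2})\,ds$. This is negligible.

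*The range $s\ge\beta/2$.* Here $\nabla_{e'}(p_sd_e)\lesssim\beta^{-1}w_\beta(e'-e)$. Move $b(d_{e'})$ back by only $\beta/4$. Then $J_{e'}^\dagger(t+s)$ becomes a sum of normal-ordered monomials with $k\ge2$ creators and times in $[t+s-\beta/4,t+s]$. Their total coefficient is $\lesssim\beta^{-1/2}$ for $k=2$, and $\lesssim1$ for $k\ge3$.

In a matching, the source line contributes $\lambda$ to the norm, and each line inside the monomial is $\lesssim\lambda$. At most two lines go from the monomial to $b_e(t)$, and they have duration at least $\beta-s$. Bound one of them by $\langle\beta-s\rangle^{-3/2}$. If there is a second, average it against $w_\beta(e'-e)$, which gives $\lambda$ by (4.2). Every matching thus contributes $\lesssim\lambda^k\langle\beta-s\rangle^{-3/2}$. The total is
$$\lesssim\beta^{-1}\big(\beta^{-1/2}\lambda^2+\lambda^3\big)\int_0^u\langle\beta-s\rangle^{-3/2}ds\lesssim\lambda^3\langle t\rangle^{-1/2}.\qquad∎$$

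For translation-invariant pair kernels, let $\operatorname{tr}A=\sum_yA((0,y),(0,y))$ be the trace per site. For kernels $F_t$ symmetric in $X$, define
$$\mathcal T[F]=\int_0^\beta\operatorname{tr}\big[(g_u\otimes p_u)V^*F_t\big]dt=-\int_0^\beta\sum_{e,y}(g_ud_e)(0)\,(p_ud_e)(y)\,F_t(e,(0,y))\,dt .$$
Write $\mathbf 0=(0,0)$. By (2.4), $\rho=\gamma(0)+c_2F_\beta(\mathbf 0,\mathbf 0)+O(\lambda^3)$. Lemma 5 and (5.1) therefore give
$$\rho=(1-\rho/S)\,\nu(0)+\mathcal T[F]+c_2F_\beta(\mathbf 0,\mathbf 0)+O(\lambda^3). \tag{5.6}$$

### 5.3 The pair function

Let $\Pi$ be the projection onto symmetric functions of two sites. Regard $M=1-\frac1{2S}1_{\rm diag}$ as a multiplication operator. Define
$$K_t=2\sum_{j=0}^{l_*}U_{t+j\beta}\,\Pi\,(1+\nu\otimes1+1\otimes\nu).$$

**Lemma 6.** We have $\mathcal T[F]=\mathcal T[KM]+O(\lambda^3)$ and $F_\beta(\mathbf 0,\mathbf 0)=M(\mathbf 0)K_\beta(\mathbf 0,\mathbf 0)+O(\lambda^3)$.

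*Proof.* Throughout, $X$ is a close pair at $x$, $Y=(0,y)$, and $\tau=t+j\beta$. Call a kernel $A_t$ *small* if
$$\Big[x\mapsto\sum_yw_u(x-y)\,|A_t(X,(0,y))|\Big]_u\lesssim\lambda^3 .$$
A small kernel contributes $O(\lambda^3)$ to $\mathcal T$, by (5.2). Taking $u=0$ shows that also $A_\beta(\mathbf 0,\mathbf 0)\lesssim\lambda^3$.

Iterating (4.5) gives
$$\begin{aligned}F_t(X,Y)={}&\sum_{j=0}^{l_*}\big(U_\tau(F_0-F_\beta)\big)(X,Y)+(U_{t+l_*\beta}F_\beta)(X,Y)\\&+\sum_{j=0}^{l_*}\int_0^{\min(\beta,\tau)}\big\langle W\big(U_{\tau-t'}(X,\cdot)\big)(t')\,b_Y^\dagger\big\rangle\,dt'.\end{aligned} \tag{5.7}$$
By (2.4), (4.2) and Lemma 3(a), the second term is $\lesssim\lambda l_*^{-1/2}(w_{l_*\beta}*\Phi)(x)$. So it is small.

*(i) The integral term is small.* Put $s=\tau-t'$, so that $s+t'+u=(j+1)\beta$. By Lemma 3(a), the coefficient of $J_eb_a$ is $\lesssim w_s'(e-x)w_s(a-x)$. Apply Lemma 4 at time $t'$. The sum over $y$ turns $\bar G_{t'}(\cdot-y)$ into $\bar G_{t'+u}(\cdot-x)$. By (4.2), the last two terms of Lemma 4 contribute at most
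$$\lambda^2\,\langle j\rangle^{-1/2}\langle\beta-t'\rangle^{-1/2}\langle s\rangle^{-1/2}\,(w_s*\bar G_{t'})(x). \tag{5.8}$$

In the first term of Lemma 4, the sum over $a$ gives $\lambda\langle j\rangle^{-1/2}$. If $t'+u\ge\beta/2$, then $\bar G_{t'+u}\lesssim\lambda$, and we again obtain (5.8). Otherwise $s\ge\beta/2$ and $t'\le\beta/2$. Then $\langle x\rangle q_{t'}(x)\lesssim\langle t'\rangle^{-1}$ gives the pointwise bound
$$w_s'\,\bar G_{t'+u}\lesssim\big(\lambda s^{-1/2}+s^{-1}\langle t'\rangle^{-1}\big)w_s\lesssim\frac\beta{\langle t'\rangle}\,\lambda s^{-1/2}w_s .$$
So in this range (5.8) holds with the extra factor $\beta/\langle t'\rangle$.

By (4.2), $[w_s*\bar G_{t'}]_u\lesssim\lambda$. The $t'$-integral of $\langle\beta-t'\rangle^{-1/2}\langle s\rangle^{-1/2}$, including the extra factor where it occurs, is $\lesssim\langle j\rangle^{-1/2}$. The total norm is $\lesssim\lambda^3\sum_{j\le l_*}\langle j\rangle^{-1}\lesssim\lambda^3$.

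*(ii) The commutator.* For arbitrary pairs $X'=(x_1,x_2)$ and $Y=(y_1,y_2)$, we have $(F_0-F_\beta)(X',Y)=\langle[b_{X'},b_Y^\dagger]\rangle$. Let $\sum'$ denote the sum over the two orders of $X'$. Then
$$\mathcal C_y:=[b_{X'},b_y^\dagger]={\sum}'\delta_{x_1y}\big(M(X')-n_y/S\big)b_{x_2},$$
$$[b_{X'},b_Y^\dagger]=b_{y_2}^\dagger\mathcal C_{y_1}+b_{y_1}^\dagger\mathcal C_{y_2}+{\sum}'\delta_{x_1y_1}\Big\{\delta_{x_2y_2}\Big(M(X')-\frac{n_{y_1}}S\Big)\Big(1-\frac{n_{y_2}}S\Big)-\frac{\delta_{y_1y_2}}S\,b_{y_2}^\dagger b_{x_2}\Big\}.$$
Taking expectations gives
$$F_0-F_\beta=2\Pi(1+\gamma\otimes1+1\otimes\gamma)M+E+E',$$
where
$$E'(X',Y)=-S^{-1}\big(\delta_{X',(y_1,y_1)}+\delta_{X',(y_2,y_2)}\big)\gamma(y_1-y_2).$$
The kernel $E$ collects the terms containing a factor $n$. By (2.4), it is bounded by the symmetrization in $X'$ and $Y$ of
$$\lambda\,\delta_{x_1y_1}\big[\delta_{x_2y_2}+\Phi(x_2-y_2)+\Phi(y_1-y_2)\big].$$
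Consequently,
$$(U_\tau E)(X,Y)\lesssim\lambda\Big[w_\tau(x)\big(w_\tau(x-y)+\lambda\big)+w_\tau(x-y)\big((w_\tau*\Phi)(x)+\Phi(y)\big)\Big].$$
Sum against $w_u(x-y)$, using $\sum_yw_u(y)w_\tau(y)\lesssim\lambda\langle j\rangle^{-3/2}$ and (4.1). The result is
$$\lesssim\lambda^2\big[w_\tau(x)+\langle j\rangle^{-3/2}(w_\tau*\Phi+\Phi)(x)\big]. \tag{5.9}$$
By (4.3), the sum over $j$ is small.

Next, $(U_\tau E')(X,Y)\lesssim(w_\tau(x)^2+w_\tau(x-y)^2)\,\Phi(y)$. If $\tau\ge\beta/2$, then $w_\tau\lesssim\lambda$ and (5.9) applies again. The remaining case, $j=0$ and $t\le\beta/2$, occurs only in $\mathcal T$. There we use
$$(g_ud_e)(0)\lesssim\langle e\rangle\beta^{-5/2},\qquad(p_ud_e)(y)\lesssim\langle e-y\rangle\beta^{-5/2},\qquad\sum_x\langle x\rangle w_t(x)^2\lesssim\langle t\rangle^{-1}.$$
In each of the two terms, apply this to the gradient that has the same argument as $w_t^2$. The other gradient, summed against $\Phi$, gives $\beta^{-1/2}\lambda$ by (4.1) and (5.2). The contribution is $\lesssim\beta^{-9/2}\int_0^\beta\langle t\rangle^{-1}dt\lesssim\lambda^3$.

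*(iii) Replacing $\gamma$ by $\nu$.* Put $\tilde\gamma=\gamma-\nu$, so that $\tilde\gamma\lesssim\lambda^2$ by (5.3). The term with $1\otimes\tilde\gamma$ is $\lesssim\lambda^2\bar w_t(x)$, and is therefore small. The same holds for the term with $\tilde\gamma\otimes1$ restricted to $y=0$. This proves the second assertion. It also allows us to drop $M$ from the remaining contribution to $\mathcal T$, which is
$$-2\int_0^\beta\sum_{l,j\le l_*}\sum_{e,a}(p_{u+l\beta}d_e)(0)\,\chi_j(e,a)\,\tilde\gamma(a)\,dt,$$
where
$$\chi_j(e,a)=\sum_y(p_ud_e)(y)\,(U_\tau\Pi)(e,(a,y))\lesssim\lambda\langle j\rangle^{-3/2}\langle u\rangle^{-1/2}w_\tau(a-e).$$
The terms with $l=0$ give $\lesssim\lambda^3\int_0^\beta\langle u\rangle^{-1}dt\lesssim\lambda^3$.

For each direction of $e$, the function $\chi_j$ depends only on $a-e$. Its sum over $a$ vanishes, by inversion through the midpoint of $e$. For $l\ge1$ we can therefore sum by parts:
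$$\|\nabla p_{u+l\beta}*\chi_j\|_1\lesssim\frac1{l\beta}\sum_a\langle a-e\rangle|\chi_j(e,a)|\lesssim\frac{\lambda}{l\,\langle j\rangle\sqrt{\beta\langle u\rangle}} .$$
Integrating in $t$, summing over $l,j\le l_*$, and multiplying by $\|\tilde\gamma\|_\infty$ gives $O(\lambda^3)$. ∎

## 6. The two-magnon terms

### 6.1 The terms of order $T^3$ cancel

For $S\ge1$ we have $c_2M(\mathbf 0)=1/(2S)$. For $S=\frac12$ the pair process cannot enter the diagonal, so $K_\beta(\mathbf 0,\mathbf 0)\lesssim e^{-6\beta}$. In both cases, (5.6) and Lemma 6 give
$$\rho=(1-\rho/S)\,\nu(0)+\mathcal T[K]+\frac{\mathcal Y}{2S}+O(\lambda^3), \tag{6.1}$$
where
$$\mathcal Y=\Big(K_\beta-\int_0^\beta(g_u\otimes p_u)V^*K_t\,dt\Big)(\mathbf 0,\mathbf 0).$$

Since $K_t=U_tK_0$, Duhamel's formula gives
$$K_\beta-\int_0^\beta U^0_uV^*K_t\,dt=U^0_\beta K_0 .$$
This accounts for the term $l=0$ of $g_u$. In $U_\beta^0K_0$, use Duhamel's formula again to replace each $U_{j\beta}$ by $U^0_{j\beta}$. The identity
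$$1+\nu\otimes1+1\otimes\nu=(1-U_\beta^0)\big((1+\nu)\otimes(1+\nu)\big)$$
makes the free sum telescope. Its value at $(\mathbf 0,\mathbf 0)$ is $2\nu(0)^2+O(\lambda^2/l_*)$.

It remains to bound this second Duhamel remainder and the terms $l\ge1$ of $g_u$. Put
$$\phi_1(x)=\beta^{-1}(\sqrt\beta+|x|)^{-1},\qquad\phi_2(x)=\langle x\rangle\,\beta^{-1}(\sqrt\beta+|x|)^{-3}.$$
We have $K_t(e,\mathbf 0)\lesssim\bar w_t(e)^2$, $\bar w_t\lesssim w_t+\phi_1$, and $\sum_{l\ge1}w'_{u+l\beta}\lesssim\phi_2$. So both remainders are
$$\lesssim\int_0^\beta\sum_x\phi_2\,(\phi_2+w_u')\,(w_t+\phi_1)^2\,dt .$$
For $t\le\beta/2$ we have $w_u'\lesssim\phi_2$, and for $t\ge\beta/2$ we have $w_t\lesssim\phi_1$. Only three sums are left:
$$\sum_x\phi_2^2w_t^2\lesssim\beta^{-5}\langle t\rangle^{-1/2},\qquad\sum_x\phi_2^2\phi_1^2\lesssim\beta^{-11/2},\qquad\sum_x\phi_2w_u'\phi_1^2\lesssim\beta^{-5}\langle u\rangle^{-1/2}.$$
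Thus $\mathcal Y=2\nu(0)^2+O(\lambda^3)$. By (5.3), equation (6.1) becomes
$$\rho=\nu(0)+\mathcal T[K]+O(\lambda^3). \tag{6.2}$$

### 6.2 Asymptotics of the trace

We now display the dependence on the field explicitly and take all kernels at $h=0$. Let $R(e,e';dv)=\delta_{ee'}\delta_0(dv)+r_v(e,e')\,dv$. Duhamel's formula gives
$$V^*U_s\Pi=V^*U_s=-\tfrac12\sum_{e,e'}\int_{[0,s]}R(e,e';dv)\,|d_e\otimes d_e\rangle\langle1_{e'}|\,U^0_{s-v}.$$
Expand $1+\nu\otimes1+1\otimes\nu$ as the sum of $z^{i_1+i_2}p_{i_1\beta}\otimes p_{i_2\beta}$ over $i_1,i_2\ge0$ with $\min(i_1,i_2)=0$. Put
$$a=l+j+1+i_1,\qquad b=j+1+i_2,\qquad A=a\beta-v,\qquad B=b\beta-v .$$
Let $e_i$ be the edge from the origin in direction $i$. By cyclicity of $\operatorname{tr}$,
$$\mathcal T[K]=-\sum_{a,b\ge1}z^{a+b}\sum_{i=1}^3\sum_{e'}\int R(e_i,e';dv)\,\Omega_{ab}(v)\,\langle1_{e'}|p_A\otimes p_B|d_{e_i}\otimes d_{e_i}\rangle. \tag{6.3}$$
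Here $\Omega_{ab}(v)$ is the sum of $|\{t\in[0,\beta]:t+j\beta\ge v\}|$ over the indices $(l,j,i_1,i_2)$ that produce $(a,b)$.

These indices are determined by $l\in\{0,\dots,a-1\}$, through $j+1=\min(a-l,b)$. Therefore
$$0\le\Omega_{ab}(v)\le a\min(\beta,A,B)_+,\qquad|\Omega_{ab}(v)-a\beta|\le av\quad\text{if }a\le l_* .$$

*The range $v\ge\beta/2$.* Put $d=\min(\langle A\rangle,\langle B\rangle,v)$. By (4.6) and $\nabla p\lesssim w'$, the sum over $e'$, without the factor $\Omega_{ab}$, is
$$\lesssim v^{-9/2}d^3\langle A\rangle^{-5/2}\langle B\rangle^{-5/2}.$$
Also $\Omega_{ab}\lesssim(A+v)\min(1,d/\beta)$. We use the elementary inequalities
$$A+v\le2v\langle A\rangle/d,\qquad d^{1/2}\lesssim v^{1/2}\min(1,d/\beta)^{1/2},\qquad d^{3/2}\le\langle A\rangle^{1/4}\langle B\rangle^{5/4}.$$
They bound the integrand by $v^{-3}\psi(A)\psi(B)$, where $\psi(A)=1_{A>0}\langle A\rangle^{-5/4}\min(1,\langle A\rangle/\beta)^{3/4}$.

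Let $v'$ be the distance from $v$ to the next multiple of $\beta$. Then $\sum_a\psi(a\beta-v)\lesssim\beta^{-3/4}\langle v'\rangle^{-1/2}$. So this range contributes
$$\lesssim\lambda\int_{\beta/2}^\infty v^{-3}\langle v'\rangle^{-1}dv\lesssim\lambda^3 .$$

*The range $v\le\beta/2$.* Let $\bar e$ denote the midpoint of $e$. Then
$$\begin{aligned}(p_Ad_{e_i})(x)&=-2\int e^{-A\varepsilon(k)}\sin\big(k\cdot(x-\bar e_i)\big)\sin\frac{k_i}2\,dk\\&=-\frac{(x-\bar e_i)_i}{2SA\,(4\pi SA)^{3/2}}+O\big(\langle x\rangle^2A^{-3}\big).\end{aligned}$$
Hence, for $a\le l_*$ and $e'=(x',y')$, the product of the last two factors in (6.3) is
$$a^{-3/2}b^{-5/2}\Big[\frac{2\pi}S\,\theta^4\,(x'-\bar e_i)_i\,(y'-\bar e_i)_i+O\big(\beta^{-9/2}\langle x'\rangle^2(\langle x'\rangle+\sqrt v)\big)\Big].$$
By (4.6), the error contributes $\lesssim\beta^{-9/2}\int_0^\beta\langle v\rangle^{-1}dv\lesssim\lambda^3$. The terms with $a>l_*$ are $O(\beta^{-4}l_*^{-1/2})$. In the main term, extending the $v$-integral to infinity costs $\beta^{-4}\int_{\beta/2}^\infty v^{-3/2}dv\lesssim\lambda^3$. We conclude that
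$$\mathcal T[K]=-\frac{2\pi\mu}S\,\mathrm{Li}_{3/2}(z)\,\mathrm{Li}_{5/2}(z)\,\theta^4+O(\lambda^3), \tag{6.4}$$
where
$$\mu=\sum_{i,e'}\int_{[0,\infty)}R(e_i,e';dv)\,(x'-\bar e_i)_i\,(y'-\bar e_i)_i .$$

### 6.3 Dyson's constant

For a total momentum $P$, define the $3\times3$ matrix
$$\hat R_{ij}(P)=\sum_{e'\parallel e_j}\int R(e_i,e';dv)\,e^{\mathrm iP\cdot(\bar e'-\bar e_i)},$$
and define $\hat r^0(P)$ from $r^0_v\,dv$ in the same way. Both are $C^2$, by the bounds in Lemma 3. Duhamel's formula gives $\hat R=(1-\hat r^0)^{-1}$.

For $e'\parallel e_j$ we have $(x'-\bar e_i)_i(y'-\bar e_i)_i=(\bar e'-\bar e_i)_i^2-\frac14\delta_{ij}$. With $\mathbf 1=(1,1,1)^{\mathsf T}$, this gives
$$-\mu=\sum_i\partial_{P_i}^2(\hat R\mathbf 1)_i(0)+\tfrac14\operatorname{Tr}\hat R(0).$$

Write the two magnon momenta as $P/2\pm k$, and put $\mathsf c_j=\cos(P_j/2)$. The definition of $r^0$ gives
$$\hat r^0_{ij}(P)=\frac1{2S}\int\frac{\cos k_i\,(\cos k_j-\mathsf c_j)}{\mathcal D_P(k)}\,dk,\qquad\mathcal D_P(k)=\sum_j(1-\mathsf c_j\cos k_j).$$
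At $P=0$ the row sums vanish, because $\int\cos k_i\,dk=0$. Let $\Pi_\perp=1-\frac13\mathbf 1\mathbf 1^{\mathsf T}$ and $\Gamma'=\Gamma/(2S-\Gamma)$. Cubic symmetry gives
$$\hat r^0(0)=\frac\Gamma{2S}\Pi_\perp,\qquad\hat R(0)=1+\Gamma'\Pi_\perp,\qquad\operatorname{Tr}\hat R(0)=3+2\Gamma' .$$

Next, $\sum_j(\cos k_j-\mathsf c_j)=-\mathcal D_P+\sum_j(1-\mathsf c_j)(1+\cos k_j)$. By dominated convergence,
$$(\hat r^0(P)\mathbf 1)_i=\sum_j\frac{P_j^2}8\Big(\hat r^0_{ij}(0)+\frac\alpha{3S}\Big)+o(|P|^2).$$
Since $\hat R\mathbf 1=\mathbf 1+\hat R\,\hat r^0\mathbf 1$, we obtain
$$\sum_i\partial_{P_i}^2(\hat R\mathbf 1)_i(0)=\frac14\operatorname{Tr}\Big[\hat R(0)\Big(\hat r^0(0)+\frac\alpha{3S}\mathbf 1\mathbf 1^{\mathsf T}\Big)\Big]=\frac14\Big(2\Gamma'+\frac\alpha S\Big).$$
Therefore
$$-\mu=\tfrac14\big(3+4\Gamma'+\alpha/S\big)=\tfrac34Q .$$

### 6.4 Proof of Theorem 1

Equations (6.2) and (6.4), with $\mu=-\frac34Q$, give the formula for $\rho(\beta,h)$ at almost every $h>0$, with a uniform error. The right derivative of a concave function is right-continuous, and the explicit terms are continuous on $[0,\infty)$. So the formula holds for every $h\ge0$, including $h=0$.

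Let $h_1=10\beta^{-1}\log\beta$. Since $H\ge h\sum_xn_x$ and the all-up state has energy zero, $0\ge\beta f\ge\log(1-z)$. For $h\ge h_1$, both $\beta f$ and the explicit terms in its expansion are therefore $O(\beta^{-10})$. For $h<h_1$, integrate the formula for $\rho$ from $h$ to $h_1$, using
$$\partial_h\,\mathrm{Li}_{5/2}(z)^2=-2\beta\,\mathrm{Li}_{3/2}(z)\,\mathrm{Li}_{5/2}(z).$$
This gives the formula for $\beta f$.

Finally, at $h=0$ the Bose integral is $\sum_{l\ge1}p_{l\beta}(0)$. The asymptotics of the Bessel function $I_0$ give
$$p_{l\beta}(0)=\big(e^{-2Sl\beta}I_0(2Sl\beta)\big)^3=\Big(\frac\theta l\Big)^{3/2}\Big(1+\frac{3\pi}4\frac\theta l+\frac{33\pi^2}{32}\frac{\theta^2}{l^2}+O\Big(\frac{\theta^3}{l^3}\Big)\Big).$$
Summing over $l$ gives the expansion of $m(\beta)$. ∎
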